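# The finiteness principle and linear extension for Zygmund spaces of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C^k\Lambda^m_\omega(\mathbb R^n)$ be the space of functions whose $k$th derivatives have $m$th differences of size $O(\omega(|h|))$. We prove that a function on an arbitrary subset of $\mathbb R^n$ extends to this space as soon as its restrictions to $N$-point subsets extend with uniformly bounded norm. The extension can be chosen linearly, and all constants depend only on $k,m,n$. This solves a problem posed by Shvartsman. It covers in particular the Zygmund spaces $B^s_{\infty,\infty}(\mathbb R^n)$ of every integer order $s\ge1$.

## 1. Introduction

Fix integers $n,m\ge1$ and $k\ge0$, and give $\mathbb R^n$ the maximum norm. Let $\Omega_m$ be the class of continuous nondecreasing functions $\omega$ on $[0,\infty)$ such that $\omega(0)=0$ and
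$$\psi(t):=\omega(t)/t^m$$
is nonincreasing, normalized by $\omega(1)=1$. The space $X=C^k\Lambda^m_\omega(\mathbb R^n)$ consists of the $F\in C^k(\mathbb R^n)$ with
$$\|F\|_X=\max_{|\alpha|\le k}\|\partial^\alpha F\|_\infty+\max_{|\alpha|=k}\ \sup_{h\ne0}\frac{\|\Delta_h^m\partial^\alpha F\|_\infty}{\omega(|h|)}<\infty,$$
where $\Delta_hF=F(\cdot+h)-F$. The choice $m=2$, $\omega(t)=t$ gives the Zygmund space $B^{k+1}_{\infty,\infty}$. For $f:E\to\mathbb R$ put
$$\|f\|_{X(E)}=\inf\{\|F\|_X:F|_E=f\},\qquad [f]_N=\sup_{S\subset E,\ \#S\le N}\|f|_S\|_{X(S)}.$$

**Theorem 1.** *There are $N$ and $C$, depending only on $k,m,n$, with the following property. For every $\omega\in\Omega_m$ and every nonempty $E\subset\mathbb R^n$, there is a linear map $T$ from $\{f:E\to\mathbb R:[f]_N<\infty\}$ to $X$ such that*
$$Tf|_E=f,\qquad \|Tf\|_X\le C[f]_N .$$
*In particular $[f]_N\le\|f\|_{X(E)}\le C[f]_N$, and $X(E)$ has a bounded linear extension operator.*

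### Previous results

The inequality $\|f\|_{X(E)}\le C[f]_N$ is the *finiteness property* of Brudnyi and Shvartsman. It was known in the following cases.

- For $n=1$ it follows from work of Whitney, Jonsson, Shevchuk and Galan; see [S2, §1].
- For $k=0$, $m=2$, Shvartsman [S1] proved it with the sharp value $N=3\cdot2^{n-1}$. Brudnyi and Shvartsman [BS1, BS2] treated linear extension in this case. They also treated the variant for $m=2$ in which the whole $k$-jet is prescribed on $E$.
- For $m=1$ and all $k,n$, Fefferman [F1, F2, F3] proved the finiteness property and constructed linear extension operators.

Other trace theorems for Besov spaces assume regularity or thickness of $E$ [JW, Ch].

Shvartsman [S2, Problem 1.2] asked whether the finiteness property holds when $m>2$, or when $m=2$ and $k>0$. To my knowledge, both this question and the existence of linear extension operators were open even for $B^2_{\infty,\infty}(\mathbb R^2)$. Theorem 1 answers both for all $k,m,n,\omega$. We do not determine the best $N$.

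### Method

We start from the device used by Fu, Sawano, Tao and Yang [FSTY], following [GR]. One compares higher-order differences with local polynomial approximation by smoothing with a convolution and telescoping through the scales. We telescope along scales adapted to $\omega$, as in real interpolation [BK].

By duality (compare [B]), Theorem 1 then becomes a decomposition problem for vector measures on a tree. Trees are also central in [FS], and a closely related tree of grid sequences is used for planar Sobolev extension in [YYZ].

Fefferman's theorems handle one level of the tree, but lose a constant factor, so they cannot simply be iterated. The main new step, in Sections 5 and 6, prevents these losses from accumulating. Each piece of the measure has a rank, and pieces of higher rank receive much smaller weights. When pieces cancel, Gaussian elimination raises their rank, and the drop in weight pays for the loss. The ranks are modelled on Fefferman's ordering of sets of multi-indices [F1].

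**Conventions.** Put $M=k+m$, and let $D$ be the dimension of the space of polynomials of degree less than $M$. Constants $C$ depend only on $k,m,n$. Two parameters, $H\ge1$ and $\varepsilon\in(0,1]$, are fixed in that order in Section 6. Until then $C$ is independent of both.

## 2. Smoothing

**Lemma 2.1.** *Let $\|F\|_X\le1$ and $0<t\le1$. There is $F_t\in C^\infty$ with*
$$\|\nabla^j(F-F_t)\|_\infty\le Ct^{k-j}\omega(t)\quad(0\le j\le k),\qquad \|\nabla^MF_t\|_\infty\le C\psi(t).$$

*Proof.* We use Steklov means, as in [JS]. The operator $\Delta_h^{k-j}$ is an average of translates of $(h\cdot\nabla)^{k-j}$. Hence
$$\|\Delta_h^M\nabla^jF\|_\infty\le C|h|^{k-j}\omega(|h|)\qquad(j\le k).$$
Also $\omega(at)\le a^m\omega(t)$ for $a\ge1$.

Fix a finite set of vectors $e$ such that the operators $\partial_e^M$ span all derivatives of order $M$. Let
$$Y=Y_0+\sum_e(U_{e,1}+\dots+U_{e,M})e,$$
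where all the random variables are independent, $Y_0$ has a $C_c^\infty$ density, and the $U_{e,l}$ are uniform on $[0,1]$. Set
$$A_sF(x)=\mathbb E\,F(x+sY),\qquad F_t=\sum_{l=1}^M(-1)^{l+1}\binom Ml A_{lt}F.$$
Then $F-F_t=(-1)^M\mathbb E\,\Delta^M_{tY}F$, which gives the first estimate. Next, $\partial_e^MA_sF$ is an average of translates of $s^{-M}\Delta_{se}^MF$. It is therefore bounded by $C\psi(s)$, which gives the second. ∎

Until the last step of the paper we assume
$$\psi(t)\to\infty\quad\text{as }t\to0.\tag{2.1}$$
Starting from $t_0=1$, choose decreasing scales $t_i$ and define $p_i,\lambda_i$ by
$$\begin{array}{llll}
i\text{ even:}&\psi(t_{i+1})=2^m\varepsilon^{-2}\psi(t_i),&p_i=M,&\lambda_i=t_i^k\omega(t_i);\\[2pt]
i\text{ odd:}&\omega(t_{i+1})=2^{-m}\omega(t_i),&p_i=k,&\lambda_i=2^{-m}\varepsilon\, t_i^k\omega(t_i).
\end{array}$$
The monotonicity of $\omega$ and $\psi$, and direct substitution, give
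$$t_{i+1}\le t_i/2,\qquad \lambda_i(t_{i+1}/t_i)^{p_i}=\varepsilon\lambda_{i+1}.\tag{2.2}$$

For a $C^M$ function $g$ with values in a normed space, define
$$\|g\|_{(i)}=\max_{|\beta|\le M}\frac{\|\partial^\beta g\|_\infty}{\kappa_i(|\beta|)},\qquad
\kappa_i(j)=\begin{cases}\lambda_it_i^{-j},&j\le p_i,\\ \varepsilon\lambda_{i+1}t_{i+1}^{-j},&j\ge p_i.\end{cases}$$
We have $\kappa_i(j)/t_i\le\kappa_i(j+1)$. So if scalar functions $h_a$ satisfy $\sum_a|\partial^\beta h_a|\le t_i^{-|\beta|}$ everywhere for $|\beta|\le M$, Leibniz's rule gives
$$\Big\|\sum_ah_ag_a\Big\|_{(i)}\le C\max_a\|g_a\|_{(i)}.\tag{2.3}$$

**Lemma 2.2.** *Let $I\ge1$.*

(a) *For scalar functions $g_i$, we have $\|\sum_{i\le I}g_i\|_X\le C\max_i\|g_i\|_{(i)}$.*

(b) *If $\|F\|_X\le1$, then $F=\sum_{i<I}g_i+g$ with $\|g_i\|_{(i)}\le C_\varepsilon$ and $\|g\|_\infty\le C_\varepsilon\lambda_I$. Here $C_\varepsilon$ depends only on $k,m,n,\varepsilon$.*

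*Proof.* The pair $(\kappa_i(k),\kappa_i(M))$ equals $(\omega(t_i),\psi(t_i))$ for even $i$, and $\varepsilon(\omega(t_{i+1}),\psi(t_{i+1}))$ for odd $i$.

(a) Let $\|g_i\|_{(i)}\le1$. From one even index to the next, $\omega(t_i)$ at least halves and $\psi(t_i)$ at least doubles. Thus the derivatives of $\sum g_i$ of order at most $k$ are bounded by $\sum_i\kappa_i(k)\le C$. Moreover
$$\sum_i\|\Delta_h^m\nabla^kg_i\|_\infty\le C\sum_{i\text{ even}}\min\{\omega(t_i),|h|^m\psi(t_i)\}\le C\omega(|h|).$$
The last step follows by summing separately over $t_i\le|h|$ and $t_i>|h|$.

(b) Take $g_0=F_{t_1}$, $g_i=F_{t_{i+1}}-F_{t_i}$ for $i\ge1$, and $g=F-F_{t_I}$. Lemma 2.1 gives the bound on $g$, and also
$$\|g_i\|_\infty\le Ct_i^k\omega(t_i),\quad\|\nabla^kg_i\|_\infty\le C\omega(t_i),\quad\|\nabla^Mg_i\|_\infty\le C\psi(t_{i+1}).$$
So $\|\nabla^jg_i\|_\infty\le C_\varepsilon\kappa_i(j)$ for $j=0,k,M$. Since $\log\kappa_i$ is affine on $[0,k]$ and on $[k,M]$, the Landau–Kolmogorov inequality gives the remaining $j$. ∎

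## 3. The tree

Let $E$ be finite and nonempty. Choose $I\ge1$ so that distinct points of $E$ are more than $2t_I$ apart.

A *node of level $i$*, where $0\le i\le I$, is a sequence $v=(z_0,\dots,z_i)$ with $z_j\in t_j\mathbb Z^n$ such that
$$E_v=\{x\in E:|x-z_j|\le t_j\text{ for all }j\le i\}\ne\emptyset .$$
Put $z_v=z_i$ and $Q_v=\{x:|x-z_v|\le2t_i\}$. Write $u\preceq v$ if $u$ extends $v$, and $u\prec v$ if in addition $u\ne v$.

The nodes form a finite forest, with roots at level $0$ and leaves at level $I$. For a leaf $\ell$, the set $E_\ell$ is a single point $x_\ell$. Different leaves may give the same point.

Let $B$ be a finite-dimensional real normed space. A *$B$-charge* is a function $\mu$ from the leaves to $B$. Let $\mu_v$ be its restriction to the leaves $\ell\preceq v$, extended by zero. We say that $\mu$ *lives under $v$* if $\mu=\mu_v$. For $v$ of level $i$ and $B^*$-valued functions $g$, put
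$$\langle\mu,g\rangle=\sum_\ell\langle\mu(\ell),g(x_\ell)\rangle,\qquad \|\mu\|_v=\sup_{\|g\|_{(i)}\le1}\langle\mu_v,g\rangle,\qquad \operatorname{cost}(\mu)=\sum_v\|\mu\|_v .$$
Then $\|\mu\|_\ell=\lambda_I|\mu(\ell)|$ for a leaf $\ell$. For a scalar charge $\nu$ and $b\in B$, we have $\|\nu\otimes b\|_v=\|\nu\|_v|b|$.

A scalar charge is *$s$-sparse* if it is supported on at most $s$ leaves. An *$s$-sparse decomposition* of $\mu$ is a finite sum $\mu=\sum_a\nu_a\otimes b_a$ in which each $\nu_a$ is $s$-sparse and $|b_a|=1$.

**Theorem 2.** *There are $\varepsilon,N,C$, depending only on $k,m,n$, such that for every $B$, every $B$-charge $\mu$ has an $N$-sparse decomposition with*
$$\sum_a\operatorname{cost}(\nu_a)\le C\operatorname{cost}(\mu).$$

We prove this in Sections 4–6. The independence of $B$ is what will give a linear operator.

**Lemma 3.1.** *Let $v$ have level $i$.*

(a) *Let $\mu$ live under $v$. Let $h$ be a scalar $C^M$ function with $|\partial^\beta h|\le t_i^{-|\beta|}$ on $Q_v$ for $|\beta|\le M$, and write $(h\mu)(\ell)=h(x_\ell)\mu(\ell)$. Then*
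$$\lambda_i\Big|\sum_\ell h(x_\ell)\mu(\ell)\Big|\le C\|\mu\|_v,\qquad \|h\mu\|_u\le C\|\mu\|_u\quad(u\preceq v).$$

(b) *Let $\nu$ be a scalar charge living under a child $w$ of $v$, and let $\|g\|_{(i)}\le1$. Let $P$ be the Taylor polynomial of $g$ of degree $p_i-1$ at a point of $Q_w$, with $P=0$ if $p_i=0$. Then*
$$|\langle\nu,g-P\rangle|\le C\varepsilon\|\nu\|_w.$$

*Proof.* (a) Multiply $h$ by a standard cutoff supported in $Q_v$ and equal to $1$ on $E_v$. The new function has $\|\lambda_ih\|_{(i)}\le C$. Testing $\mu$ against $\lambda_ih\,b^*$ for unit vectors $b^*\in B^*$ gives the first bound. The second follows from (2.3) at the level of $u$.

(b) On $Q_w$ we have $|\partial^\beta(g-P)|\le C\varepsilon\lambda_{i+1}t_{i+1}^{-|\beta|}$. For $|\beta|<p_i$ this is Taylor's theorem, and for $p_i\le|\beta|\le M$ it follows from the definition of $\kappa_i$. Now apply (a) at $w$. ∎

We will use the seminorms
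$$c_v=\sum_{u\prec v}\|\cdot\|_u,\qquad c_v'=\sum_{w\text{ child of }v}\|\cdot\|_w,\qquad q_v=c_v+2\|\cdot\|_v .$$
If $v$ is not a leaf, then $c_v$ is a norm on the charges living under $v$. Also $c_v(\nu)=\sum_wc_v(\nu_w)$, the sum being over the children of $v$.

## 4. A single node

We use the following theorem of Fefferman. Let $1\le p\le M$. Let $\mathcal P$ be the space of polynomials of degree less than $p$, and let $J_zG\in\mathcal P$ be the Taylor polynomial of $G$ at $z$. The space $C^{p-1,1}(\mathbb R^n)$ carries its usual inhomogeneous norm.

A nonempty closed, convex, symmetric set $\sigma\subset\mathcal P$ is *Whitney convex at $z$ with constant $A$* if $J_z(PQ)\in A\sigma$ whenever $P\in\sigma$, $Q\in\mathcal P$, $0<\delta\le1$, and
$$|\partial^\beta P(z)|\le\delta^{p-|\beta|},\qquad|\partial^\beta Q(z)|\le\delta^{-|\beta|}\qquad(|\beta|<p).\tag{4.1}$$

**Theorem F** (Fefferman [F2, F3]). *There is $k^\#=k^\#(M,n)$ with the following property. Let $Z\subset\mathbb R^n$ be finite, and for each $z\in Z$ let $\sigma_z$ be Whitney convex at $z$ with constant $A$. Then there is a linear map $\mathcal T:\mathcal P^Z\to C^{p-1,1}(\mathbb R^n)$ for which the following holds.*

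*Let $f=(f_z)\in\mathcal P^Z$. Suppose that for each $S\subset Z$ with $\#S\le k^\#$ there is $G$ with $\|G\|_{C^{p-1,1}}\le1$ and $J_zG-f_z\in\sigma_z$ for $z\in S$. Then $\|\mathcal Tf\|_{C^{p-1,1}}\le A'$ and $J_z\mathcal Tf-f_z\in A'\sigma_z$ for all $z\in Z$. Here $A'$ depends only on $A,M,n$.*

This combines the finiteness theorem for jets in [F2] with the linear extension theorem for jets in [F3], both for the modulus of continuity $t$.

The case $p=1$ is elementary. There $\sigma_z=\{|y|\le r_z\}$ with $r_z\in[0,\infty]$, and the hypothesis gives $|f_z|\le1+r_z$ and $|f_z-f_{z'}|\le C|z-z'|+r_z+r_{z'}$. Run through the points with $r_z\le1$ in order of increasing $r_z$. Keep $z$ if its distance from each point already kept exceeds $r_z$. Then $f$ is bounded and Lipschitz on the kept points, and Whitney's linear Lipschitz extension from those points has the required properties.

Put $L=k^\#D+1$.

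**Lemma 4.1.** *Let $v$ be a node that is not a leaf, and let $s\ge1$. Let $\mu=\sum_a\nu_a\otimes b_a$ be an $s$-sparse decomposition whose terms live under $v$. Then $\mu$ has an $Ls$-sparse decomposition $\sum_a\nu_a'\otimes b_a'$, with terms living under $v$, such that*
$$\sum_aq_v(\nu_a')\le C\Big(\sum_ac_v(\nu_a)+\|\mu\|_v\Big).$$

*Proof.* Let $i$ be the level of $v$, and write $c=c_v$, $p=p_i$. If $p=0$, Lemma 3.1(b) gives $\|\nu_a\|_v\le Cc(\nu_a)$, so the given decomposition works.

Assume $p\ge1$. Dilate $\mathbb R^n$ and multiply all the $\lambda_j$ by one constant, so that $t_i=\lambda_i=1$. Put $\tau=t_{i+1}$, so that $\tau^p=\varepsilon\lambda_{i+1}$. The children $w$ of $v$ have distinct centres $z_w$. Write $J_w=J_{z_w}$.

The infimum of $\sum_aq_v(\nu_a')$ over $Ls$-sparse decompositions is a norm on the $B$-charges under $v$. Let $\Phi$ be a norming functional for $\mu$, and write $\Phi_b(\nu)=\Phi(\nu\otimes b)$. Then
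$$|\Phi_b(\nu)|\le|b|\,\big(c(\nu)+2\|\nu\|_v\big)\quad\text{for all $Ls$-sparse $\nu$ under $v$}.\tag{4.2}$$
It suffices to bound $\Phi(\mu)$ by the right side of the assertion.

For a linear functional $\Psi$ on the scalar charges under a child $w$, define the norm
$$|\Psi|_w=\sup\{|\Psi(\nu)|/c(\nu):\ \nu\ne0\text{ is $s$-sparse and lives under }w\}.$$
We regard a function $h$ as the functional $\langle\cdot,h\rangle$. By Lemma 3.1(a),
$$|\partial^\beta h|\le\tau^{p-|\beta|}\text{ on }Q_w\text{ for all }|\beta|\le M\quad\Longrightarrow\quad|h|_w\le C.\tag{4.3}$$

*Step 1. The set $\sigma_w=\{P\in\mathcal P:|P|_w\le1\}$ is Whitney convex at $z_w$ with constant $C$.*

Let $P\in\sigma_w$ and $Q$ satisfy (4.1). The Taylor coefficients of $PQ$ of degree $j$ at $z_w$ are at most $C\delta^{p-j}$ in size. If $\delta\le\tau$, then (4.3) gives $|J_w(PQ)|_w\le C$.

If $\delta>\tau$, then (4.3) gives $|PQ-J_w(PQ)|_w\le C$. In this case, for $s$-sparse $\nu$ under $w$, Lemma 3.1(a) gives
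$$|\langle\nu,PQ\rangle|=|\langle Q\nu,P\rangle|\le c(Q\nu)\le Cc(\nu).$$
So again $|J_w(PQ)|_w\le C$.

*Step 2. Let $|b|=1$, and let $S$ be a set of at most $k^\#$ children. There is $g$ with $\|g\|_{(i)}\le4$ and $|\Phi_b-J_wg|_w\le C$ for all $w\in S$.*

We use the following fact twice. In finite dimensions, the closure of a symmetric convex set $K$ is contained in $aK$ for every $a>1$.

Let $\mathcal J\subset\mathcal P^S$ be the closure of $\{(J_wg)_{w\in S}:\|g\|_{(i)}\le3\}$. It is compact and convex. Each pair $(w,\nu)$, with $w\in S$ and $\nu$ an $s$-sparse charge under $w$, defines a closed convex constraint on $(P_w)\in\mathcal J$:
$$|\Phi_b(\nu)-\langle\nu,P_w\rangle|\le C_0\,c(\nu).$$

Any $L$ of these constraints involve at most $Ls$ leaves in total. On charges supported on those leaves, (4.2) and the Hahn–Banach theorem give $\Phi_b=\Phi'+\Phi''$ with $|\Phi'|\le c$ and $|\Phi''|\le2\|\cdot\|_v$. By the bipolar theorem, $\Phi''=\langle\cdot,g\rangle$ there, for some $g$ with $\|g\|_{(i)}\le3$. By Lemma 3.1(b), the jets of $g$ satisfy the $L$ constraints, for a suitable $C_0=C_0(k,m,n)$.

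Since $\dim\mathcal P^S\le L-1$, Helly's theorem gives a point of $\mathcal J$ satisfying all the constraints. This point consists of the jets of some $g$ with $\|g\|_{(i)}\le4$.

*Step 3. Conclusion.*

For each child $w$, the functionals given by $\mathcal P$ form a subspace of dimension at most $D$. By Auerbach's lemma there is a projection onto it of norm at most $D$ with respect to $|\cdot|_w$. Apply this projection to $\Phi_b$, and lift the result linearly to $\mathcal P$. By Step 2 with $S=\{w\}$, we get $f_w(b)\in\mathcal P$, linear in $b$, with
$$|\Phi_b-f_w(b)|_w\le C|b|.$$

By Steps 1 and 2, Theorem F applies to $(f_w(b))_w/(C|b|)$ for $b\neq0$. We obtain $G_b$, linear in $b$, with
$$\|G_b\|_{C^{p-1,1}}\le C|b|,\qquad|\Phi_b-J_wG_b|_w\le C|b|\quad\text{for all }w.$$

Let $g_b=G_b*\eta_\tau$, where $\eta_\tau=\tau^{-n}\eta(\cdot/\tau)$ and convolution with $\eta\in C_c^\infty$ reproduces $\mathcal P$. Then $\|g_b\|_{(i)}\le C|b|$. Since $g_b-J_wG_b=(G_b-J_wG_b)*\eta_\tau$, Taylor's theorem and (4.3) give $|g_b-J_wG_b|_w\le C|b|$. Hence $|\Phi_b-g_b|_w\le C|b|$.

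The linear family $(g_b)$ defines a $B^*$-valued function $g$ with $\|g\|_{(i)}\le C$. Therefore
$$\Phi(\mu)=\langle\mu,g\rangle+\sum_a\sum_w(\Phi_{b_a}-g_{b_a})\big((\nu_a)_w\big)\le C\|\mu\|_v+C\sum_ac(\nu_a).\qquad∎$$

## 5. Frames

List the multi-indices of degree less than $M$ as $\beta_1,\dots,\beta_D$, with $d_j=|\beta_j|$ nondecreasing. Given a base point $y$, a scale $t>0$ and a factor $\lambda>0$, define the *moments* of a charge by
$$\pi_j(\mu)=\lambda\sum_\ell\Big(\frac{x_\ell-y}{t}\Big)^{\beta_j}\mu(\ell),\qquad\pi(\mu)=\max_j|\pi_j(\mu)|.$$

For nonempty $A\subset\{1,\dots,D\}$ let $r(A)=\sum_{j\in A}2^{D-j}$. Then $1\le r(A)<R:=2^D$, and
$$r\big((A\cap[1,l))\cup\{l\}\big)>r(A)\qquad\text{if }l\notin A.\tag{5.1}$$
For $1\le r\le R$ put $N_r=(L+D)^r$.

**Definition.** A *frame* of *mass* $\mathfrak m>0$ is a family $\mathcal F=(e_j)_{j\in A}$ of scalar charges, with $A\neq\emptyset$, such that for each $j\in A$:

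1. $|\pi_j(e_j)|=\pi(e_j)=\mathfrak m$;
2. $\pi_l(e_j)=0$ for all $l\in A$ with $l<j$;
3. $e_j$ is $N_{r(A\cap[1,j])}$-sparse.

Its *rank* is $r(\mathcal F)=r(A)$, and its *head* is $e_{\max A}$.

We also allow *null frames*. A null frame consists of one $N_R$-sparse charge, its head, all of whose moments vanish. It has mass $0$ and rank $R$.

The factor $\lambda$ affects only the mass. Nonzero multiples and nonempty initial segments of frames are frames. For a seminorm $q$, write $q(\mathcal F)$ for the sum of $q$ over the members of $\mathcal F$.

**Lemma 5.1 (elimination).** *Let $\mathcal F=(e_j)_{j\in A}$ have mass $1$ and rank $r$. For each $j\in A$ there is a linear combination $\gamma_j$ of the moments $\pi_l$, $l\in A\cap[1,j]$, with coefficients bounded by $C$, such that the following holds.*

*For every $LN_r$-sparse $\nu$, the charge $\nu-\sum_j\gamma_j(\nu)e_j$ is the head of a frame $\mathcal F'$ of rank greater than $r$. The members of $\mathcal F'$ lie in the span of $\nu$ and the $e_j$. For every seminorm $q$,*
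$$q(\mathcal F')\le q(\nu)+C\pi(\nu)\,q(\mathcal F).$$

*Proof.* The matrix $(\pi_l(e_j))_{l,j\in A}$ is lower triangular, with diagonal entries $\pm1$ and all entries bounded by $1$. Forward substitution gives $\gamma_j$ such that $\nu'=\nu-\sum_j\gamma_j(\nu)e_j$ has $\pi_l(\nu')=0$ for all $l\in A$. The charge $\nu'$ is $N_{r+1}$-sparse, and $\pi(\nu')\le C\pi(\nu)$.

If $\pi(\nu')=0$, take the null frame with head $\nu'$. Otherwise choose $l$ with $|\pi_l(\nu')|=\pi(\nu')$. Then $l\notin A$. Let $\mathcal F'$ consist of the charges $\pi(\nu')e_j$ for $j\in A\cap[1,l)$, together with $\nu'$ in position $l$. By (5.1), this is a frame of rank greater than $r$. The estimate follows in both cases from the bounds on $\gamma_j(\nu)$ and $\pi(\nu')$. ∎

Define weights by
$$K_1=\tfrac14,\qquad K_{r+1}=K_r^2/H .$$
They decrease, and $\sum_{r'\ge r}K_{r'}\le2K_r$.

**Lemma 5.2 (change of scale).** *Let $H$ be sufficiently large in terms of $k,m,n$. Let $\mathcal F$ be a frame at scale $s_0$, and let $t\ge s_0$. Then the head of $\mathcal F$ is the sum of the heads of finitely many frames $\mathcal F'$ at scale $t$, with the same base point. Their members lie in the span of the members of $\mathcal F$. For every seminorm $q$,*
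$$\sum_{\mathcal F'}K_{r(\mathcal F')}\,q(\mathcal F')\le K_{r(\mathcal F)}\,q(\mathcal F).$$

*Proof.* We use downward induction on $r=r(\mathcal F)$. A null frame is null at every scale, so assume $r<R$. Keep $\lambda$ fixed, and let $j_*=\max A$. For $s\ge s_0$ put
$$e_j(s)=(s_0/s)^{d_{j_*}-d_j}e_j,\qquad\mathcal F(s)=(e_j(s))_{j\in A}.$$
The head is unchanged, and $q(\mathcal F(s))\le q(\mathcal F)$.

Compute moments at scale $s$. Conditions 2 and 3 still hold, and the numbers $|\pi_j(e_j(s))|$, $j\in A$, are all equal. The ratio
$$|\pi_l(e_j(s))|\big/|\pi_j(e_j(s))|$$
equals its value at $s_0$ times $(s/s_0)^{d_j-d_l}$. So $\mathcal F(s)$ is a frame at scale $s$ as long as all these ratios are at most $1$. Let $s$ be the largest such scale in $[s_0,t]$. If $s=t$, we are done.

Otherwise some ratio with $d_l<d_j$ equals $1$. Then $l<j$, and $l\notin A$ by condition 2. Form $\mathcal G$ from the members of $\mathcal F(s)$ with index less than $l$, together with $e_j(s)$ in position $l$. By (5.1), $\mathcal G$ is a frame at scale $s$ of rank greater than $r$. It has the same mass as $\mathcal F(s)$, and $q(\mathcal G)\le q(\mathcal F)$.

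Apply Lemma 5.1 to $\mathcal G$, normalized to mass $1$, and to $\nu=e_{j_*}$. The moments of $\nu$ with index in $A\cap[1,l)$ vanish, so only $\gamma_l(\nu)$ can be nonzero. Thus $e_{j_*}$ is a bounded multiple of the head of $\mathcal G$, plus the head of another frame of rank greater than $r$.

These frames have total $q$-value at most $Cq(\mathcal F)$. Apply the induction hypothesis to each of them. The result follows because $CK_{r+1}\le K_r$ for large $H$. ∎

## 6. Proof of Theorem 2

Let $v$ have level $i$. A *frame at $v$* is a frame with $t=t_i$, $\lambda=\lambda_i$ and base point in $E_v$, whose members live under $v$. Different frames may have different base points. For any such base point, Lemma 3.1(a) gives
$$\pi(\mu)\le C\|\mu\|_v\tag{6.1}$$
for all scalar charges and $B$-charges $\mu$ under $v$.

A *representation at $v$* is a finite sum $\mu=\sum_a\nu_a\otimes b_a$, where $|b_a|=1$ and $\nu_a$ is the head of a specified frame $\mathcal F_a$ at $v$. With $r_a=r(\mathcal F_a)$, its weighted value for a seminorm $q$ is
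$$W(q)=\sum_aK_{r_a}\,q(\mathcal F_a).$$
This is additive in $q$. The point of the next lemma is that $W(c_v)$ appears with coefficient exactly $1$.

**Lemma 6.1.** *One can fix $H$ and $C_2$, depending only on $k,m,n$, so that the following holds for every $\varepsilon\in(0,1]$. Let $v$ be a node that is not a leaf, and let $\mu$ have a representation at $v$. Suppose that for each $a$ there is a child $w$ such that the members of $\mathcal F_a$ live under $w$ and its base point lies in $E_w$. Put*
$$\Delta=\|\mu\|_v+\varepsilon\sum_ac_v'(\mathcal F_a).$$
*Then $\mu$ has a representation at $v$ whose weighted value $\widetilde W$ satisfies*
$$\widetilde W(q_v)\le W(c_v)+C_2\Delta .$$

*Proof.* Let $m_a$ be the mass of $\mathcal F_a$, and put
$$c_a=c_v(\mathcal F_a),\qquad \Sigma=\sum_a\min(c_a,m_a).$$
Call $a$ *cheap* if $c_a<m_a$. Lemma 3.1(b), applied at the base point of $\mathcal F_a$, gives
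$$\|\mathcal F_a\|_v\le C\big(m_a+\varepsilon c_v'(\mathcal F_a)\big)\le C(m_a+c_a).\tag{6.2}$$

*Step 1. A replacement operation.*

Let $J$ be a set of indices. Let $a_0\in J$ have the largest rank $r$ occurring in $J$, and assume $r<R$. Put
$$\mu_J=\sum_{a\in J}\nu_a\otimes b_a,\qquad c_J=\sum_{a\in J}c_a,\qquad\Sigma_J=\sum_{a\in J}\min(c_a,m_a),$$
$$\Xi=\Delta+\sum_{a\notin J}m_a,\qquad\rho=c_{a_0}/m_{a_0}.$$

We keep the terms with $a\notin J$ unchanged. By (6.2),
$$\sum_{a\notin J}K_{r_a}q_v(\mathcal F_a)\le\sum_{a\notin J}K_{r_a}c_a+C\Xi,\qquad\|\mu_J\|_v\le C\Xi.\tag{6.3}$$

Again by (6.2), the terms of $J$ that are not cheap satisfy $\sum\|\nu_a\|_v\le C(\Sigma_J+\Delta)$. Hence the sum of the cheap terms of $J$ has $\|\cdot\|_v\le C(\Xi+\Sigma_J)$. The cheap terms of $J$ also satisfy $\sum c_v(\nu_a)\le\Sigma_J$.

Apply Lemma 4.1, with $s=N_r$, to the sum of these cheap terms, and leave the other terms of $J$ alone. This gives an $LN_r$-sparse decomposition $\mu_J=\sum_\alpha\nu'_\alpha\otimes b'_\alpha$ with
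$$\sum_\alpha\|\nu_\alpha'\|_v\le C(\Xi+\Sigma_J),\qquad\sum_\alpha q_v(\nu'_\alpha)\le C(\Xi+c_J).\tag{6.4}$$

Let $\mathcal F=(e_j)=\mathcal F_{a_0}/m_{a_0}$. By (6.2), $q_v(\mathcal F)\le C(1+\rho)$. Apply Lemma 5.1 to this one frame and to every $\nu'_\alpha$. Since the $\gamma_j$ are linear,
$$\mu_J=\sum_je_j\otimes\gamma_j(\mu_J)+\sum_\alpha\nu''_\alpha\otimes b_\alpha',$$
where $\nu''_\alpha$ is the head of a frame $\mathcal F'_\alpha$ at $v$ of rank greater than $r$.

Each $e_j$ is the head of an initial segment of $\mathcal F$. By (6.1) and (6.3), $|\gamma_j(\mu_J)|\le C\Xi$. So the first sum has a representation whose weighted $q_v$-value is at most $C(1+\rho)\Xi$. For the second sum, Lemma 5.1, (6.1) and (6.4) give
$$\sum_\alpha q_v(\mathcal F_\alpha')\le C(\Xi+c_J)+C(1+\rho)(\Xi+\Sigma_J),$$
and all these frames have weight at most $K_{r+1}$. Since $\Sigma_J\le\min(c_J,\Sigma)$, the new representation of $\mu$ satisfies
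$$\widetilde W(q_v)\le\sum_{a\notin J}K_{r_a}c_a+C_1\Big[(1+\rho)\Xi+K_{r+1}(c_J+\rho\Sigma)\Big].\tag{6.5}$$

The constant $C_1$ does not depend on $H$ or $\varepsilon$. Fix $H\ge11C_1$, large enough also for Lemma 5.2.

*Step 2. The case $K_R\Sigma\le\Delta$.*

Let $J$ be the set of cheap indices, and let $a_0\in J$ have the largest rank. Cheap frames are not null, so Step 1 applies. We have $\rho<1$, $c_J\le\Sigma$ and $\Xi\le\Delta+\Sigma$. By (6.5),
$$\widetilde W(q_v)\le W(c_v)+C(\Delta+\Sigma)\le W(c_v)+C_2\Delta,$$
where $C_2=2C/K_R$. If there are no cheap indices, the original representation satisfies this bound by (6.2).

*Step 3. The case $\Delta<K_R\Sigma$.*

The total mass is at least $\Sigma>0$, and $\sum_rK_r<1$. So there is a largest $r$ such that the frames of rank $r$ have total mass at least $K_r\Sigma$. Necessarily $r<R$. Let $J=\{a:r_a\le r\}$, and choose $a_0$ of rank $r$ with the least ratio $c_a/m_a$. Then
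$$\rho\Sigma\le c_J/K_r.$$
By the maximality of $r$,
$$\sum_{a\notin J}m_a\le2K_{r+1}\Sigma\le\Sigma/2 .$$
It follows that $\Xi\le3K_{r+1}\Sigma$. It also follows that $\Sigma\le c_J+\Sigma/2$, so $\Sigma\le2c_J$. The bracket in (6.5) is therefore at most
$$K_{r+1}(3\Sigma+4\rho\Sigma+c_J)\le\frac{11K_{r+1}}{K_r}\,c_J=\frac{11}{H}K_r\,c_J .$$
Since $K_rc_J\le\sum_{a\in J}K_{r_a}c_a$, we obtain $\widetilde W(q_v)\le W(c_v)$. ∎

*Proof of Theorem 2.* We may assume $C_2\ge2$. Fix $\varepsilon=K_R/C_2$ and $N=N_R$. We show, by induction from the leaves, that each $\mu_v$ has a representation at $v$ with
$$W(q_v)\le C_2\sum_{u\preceq v}\|\mu\|_u.\tag{6.6}$$

At a leaf $\ell$ with $\mu(\ell)\ne0$, take the base point $x_\ell$, the set $A=\{1\}$, the charge $e_1=|\mu(\ell)|\mathbf 1_\ell$ and the vector $\mu(\ell)/|\mu(\ell)|$. Then $W(q_\ell)\le2\|\mu\|_\ell$. If $\mu(\ell)=0$, take the empty sum.

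Now suppose that the children $w$ of $v$ have such representations. Move all their frames to the scale of $v$ by Lemma 5.2. On charges under $w$ we have $q_w=c_v+c_v'$. So we obtain a representation of $\mu_v$ that satisfies the hypothesis of Lemma 6.1, with
$$W(c_v)+W(c_v')\le C_2\sum_{u\prec v}\|\mu\|_u .$$
By the choice of $\varepsilon$, we have $C_2\Delta\le C_2\|\mu\|_v+W(c_v')$. Lemma 6.1 now gives (6.6).

At a root $v$, each head $\nu_a$ is $N$-sparse and $\operatorname{cost}(\nu_a)\le q_v(\mathcal F_a)$. Summing (6.6) over the roots gives
$$\sum_a\operatorname{cost}(\nu_a)\le C_2K_R^{-1}\operatorname{cost}(\mu).\qquad∎$$

## 7. Proof of Theorem 1

The parameter $\varepsilon$ is now fixed in terms of $k,m,n$.

### Finite sets

Assume that $E$ is finite and that (2.1) holds. Let $B=\mathbb R^E$ with the norm $[\,\cdot\,]_N$, and let $\delta_x\in B^*$ be evaluation at $x$. Define the symmetric convex set
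$$\mathcal K=\Big\{\Big(\sum_{i\le I}g_i\Big)\Big|_E:\ g_i:\mathbb R^n\to B^*,\ \|g_i\|_{(i)}\le1\Big\}\subset(B^*)^E .$$

It suffices to show that $(\delta_x)_{x\in E}\in C\mathcal K$. Indeed, the corresponding functions $g_i$ then define a linear extension operator $Tf=\sum_i\langle f,g_i\rangle$, and Lemma 2.2(a) gives $\|Tf\|_X\le C[f]_N$. By the bipolar theorem, it is enough to prove that for every $\xi:E\to B$,
$$\sum_{x\in E}\langle\xi(x),\delta_x\rangle\le C\,\|\xi\|_{\mathcal K},\qquad\text{where }\ \|\xi\|_{\mathcal K}=\sup_{G\in\mathcal K}\sum_{x\in E}\langle\xi(x),G(x)\rangle.\tag{7.1}$$

Choose a smooth $\theta\ge0$, supported in $[-1,1]^n$, whose integer translates sum to $1$. For a node $v=(z_0,\dots,z_i)$ put
$$\Theta_v(x)=\prod_{j\le i}\theta\big((x-z_j)/t_j\big).$$
Apply Leibniz's rule and sum over all sequences $(z_0,\dots,z_i)$. Each undifferentiated factor sums to exactly $1$. A factor at level $j$ that is differentiated $l\ge1$ times has absolute sum at most $(C/t_j)^l$. So for $|\beta|\le M$,
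$$\sum_{v\text{ of level }i}|\partial^\beta\Theta_v|\le\Big(C\sum_{j\le i}t_j^{-1}\Big)^{|\beta|}\le Ct_i^{-|\beta|}.\tag{7.2}$$

Lift $\xi$ to the $B$-charge $\mu(\ell)=\Theta_\ell(x_\ell)\,\xi(x_\ell)$. For $x\in E$ and every node $v$,
$$\sum_{\ell\preceq v,\ x_\ell=x}\Theta_\ell(x)=\Theta_v(x),\qquad \sum_{\ell:\ x_\ell=x}\Theta_\ell(x)=1.$$
Hence, for any choice of $B^*$-valued test functions $g_v$,
$$\sum_v\langle\mu_v,g_v\rangle=\sum_{x\in E}\Big\langle\xi(x),\ \sum_{i\le I}\ \sum_{v\text{ of level }i}\Theta_v(x)g_v(x)\Big\rangle.$$
By (7.2) and (2.3), this shows that $\operatorname{cost}(\mu)\le C\|\xi\|_{\mathcal K}$.

Decompose $\mu=\sum_a\nu_a\otimes b_a$ by Theorem 2. Each $b_a$ is a function on $E$ with $[b_a]_N=1$. So there is $F_a$ with $\|F_a\|_X\le2$ that agrees with $b_a$ at the points $x_\ell$ with $\nu_a(\ell)\ne0$, of which there are at most $N$.

Split $F_a$ by Lemma 2.2(b). Pair its $i$th term with the restrictions of $\nu_a$ to the nodes of level $i$, and pair the remainder with the leaves. This gives $|\langle\nu_a,F_a\rangle|\le C\operatorname{cost}(\nu_a)$. Therefore
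$$\sum_x\langle\xi(x),\delta_x\rangle=\sum_\ell\langle\mu(\ell),\delta_{x_\ell}\rangle=\sum_a\langle\nu_a,F_a\rangle\le C\operatorname{cost}(\mu)\le C\|\xi\|_{\mathcal K}.$$
This proves (7.1).

### The general case

Let $E$ and $\omega\in\Omega_m$ be arbitrary. For $0<\delta\le1$, the function
$$\omega_\delta(t)=\max\{\omega(t),\delta\sqrt t\}$$
belongs to $\Omega_m$, satisfies (2.1) and dominates $\omega$. For nonempty finite $E'\subset E$, let $T_{E',\delta}$ be the operator just constructed for $E'$ and $\omega_\delta$. If $[f]_N<\infty$, then
$$\|T_{E',\delta}(f|_{E'})\|_{C^k\Lambda^m_{\omega_\delta}}\le C[f]_N .$$

These functions form a bounded set in $C^k\Lambda^m_{\omega_1}$. By Lemma 2.1 and the Landau–Kolmogorov inequality, their derivatives of order at most $k$ are equicontinuous. So they form a relatively compact set in $C^k_{\mathrm{loc}}(\mathbb R^n)$.

Direct the pairs $(E',\delta)$ by increasing $E'$ and decreasing $\delta$, and fix an ultrafilter containing all tails. Let $Tf$ be the limit of $T_{E',\delta}(f|_{E'})$ in $C^k_{\mathrm{loc}}$ along this ultrafilter. Then $T$ is linear and $Tf|_E=f$. Since $\omega_\delta\to\omega$ pointwise, the bounds on derivatives and differences pass to the limit and give $\|Tf\|_X\le C[f]_N$. ∎

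## References

[B] A. Brudnyi, *On properties of geometric preduals of $C^{k,\omega}$ spaces*, arXiv:1607.04824.

[BK] Yu. Brudnyi and N. Krugljak, *Interpolation Functors and Interpolation Spaces I*, North-Holland, 1991.

[BS1] Yu. Brudnyi and P. Shvartsman, *The Whitney problem of existence of a linear extension operator*, J. Geom. Anal. 7 (1997), 515–574.

[BS2] Yu. Brudnyi and P. Shvartsman, *The trace of jet space $J^k\Lambda^\omega$ to an arbitrary closed subset of $\mathbb R^n$*, Trans. Amer. Math. Soc. 350 (1998), 1519–1553.

[Ch] A. Y. Chikalov, *Traces of Besov and Lizorkin–Triebel spaces to thick subsets of $\mathbb R^n$*, arXiv:2609.19520.

[F1] C. Fefferman, *A sharp form of Whitney's extension theorem*, Ann. of Math. 161 (2005), 509–577.

[F2] C. Fefferman, *A generalized sharp Whitney theorem for jets*, Rev. Mat. Iberoam. 21 (2005), 577–688.

[F3] C. Fefferman, *Extension of $C^{m,\omega}$-smooth functions by linear operators*, Rev. Mat. Iberoam. 25 (2009), 1–48.

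[FS] C. Fefferman and P. Shvartsman, *Sharp finiteness principles for Lipschitz selections*, Geom. Funct. Anal. 28 (2018), 1641–1705.

[FSTY] X. Fu, Y. Sawano, J. Tao and D. Yang, *Characterization of vanishing Campanato spaces via ball Banach function spaces and its applications*, arXiv preprint, August 2025.

[GR] J. García-Cuerva and J. L. Rubio de Francia, *Weighted Norm Inequalities and Related Topics*, North-Holland, 1985.

[JS] H. Johnen and K. Scherer, *On the equivalence of the K-functional and moduli of continuity and some applications*, Lecture Notes in Math. 571, Springer, 1977, 119–140.

[JW] A. Jonsson and H. Wallin, *Function Spaces on Subsets of $\mathbb R^n$*, Harwood, 1984.

[S1] P. Shvartsman, *Traces of functions of Zygmund class*, Siberian Math. J. 28 (1987), 853–863.

[S2] P. Shvartsman, *The Whitney extension problem for Zygmund spaces and Lipschitz selections in hyperbolic jet-spaces*, arXiv:0905.2602.

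[YYZ] D. Yang, W. Yuan and Y. Zhao, *Planar Sobolev extension and trace*, arXiv:2612.16956.
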